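\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{protocol}{Protocol}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Near}{\mathrm{Near}}
\newcommand{\gap}{\textsc{Gap}_\eps}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Communication Complexity of Approximate Fair Division\\ with Many Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a proportional allocation of indivisible goods exists. How close to proportional can players with submodular valuations get with polynomial communication? This is the submodular Santa Claus problem. With $N$ players and goods in total, a factor $N^\eps$ is known to be achievable for every fixed $\eps>0$, while the published lower bounds are constants. We prove that the known guarantee is best possible. A factor $N^\eps$ requires $N^{\Omega(1/\sqrt\eps)}$ bits, so polynomial communication cannot achieve a constant, polylogarithmic or $N^{o(1)}$ factor. The bound is unconditional, holds for randomized protocols and gross substitutes valuations, and has an analog for envy-freeness. Our hard instances are arborescence instances, the special case at the core of the known algorithms. For this class we also give a protocol with communication $N^{\widetilde O(1/\sqrt\eps)}$, which nearly matches the lower bound.
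\end{abstract}

\section{Introduction}

A set of $m$ indivisible items is to be divided among $n$ players, each of whom knows only her own valuation. An allocation is \emph{$c$-proportional} ($c$-Prop) if every player values her bundle at no less than $c/n$ times the whole set. It is \emph{$c$-envy-free} ($c$-EF) if she values it at no less than $c$ times any other bundle.

Plaut and Roughgarden~\cite{PR} asked how much the players must communicate to decide whether such an allocation exists. For two players with submodular valuations they found efficient protocols. For three or more, they showed that the decision takes exponential communication, for every $c>0$.

That lower bound concerns an exact threshold. Between its yes- and no-instances, the best achievable $c$ changes by a factor of only $1-O(1/m)$. It therefore leaves open whether a cheap protocol can always find an allocation that is \emph{nearly} as fair as possible.

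For proportionality, this is a well-known problem. After scaling the valuations, the best $c$ is the largest value that can be given to all players at once, and approximating it is the \emph{Santa Claus problem}~\cite{BS}. Let $N=n+m$. Chakrabarty, Chuzhoy and Khanna~\cite{CCK} gave an $N^\eps$-approximation in time $N^{O(1/\eps)}$ for additive valuations, and a polylogarithmic approximation in quasi-polynomial time. Bamas, Morell and Rohwedder~\cite{BMR} extended both results to submodular valuations.

The published lower bounds for submodular valuations are small constants, such as NP-hardness below a factor of $2$~\cite{BD}. A constant approximation has thus remained possible, and constant approximations do exist for the sum~\cite{Von} and the geometric mean~\cite{LV} of the players' values.

\subsection{Our results}

We determine which approximation factors polynomial communication can achieve. Table~\ref{tbl} summarizes the bounds.

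\subsubsection{The limit of polynomial communication}

Our main result (Theorem~\ref{thm:lower}) is that an $N^\eps$-approximation for submodular valuations requires
\[
N^{\Omega(1/\sqrt\eps)}
\]
bits of communication, even with randomization. Hence polynomial communication achieves $N^\eps$ for every fixed $\eps$, by~\cite{BMR}, and achieves no factor $N^{o(1)}$.

No complexity assumption is involved. In particular, no algorithm making polynomially many value or demand queries has a constant or polylogarithmic ratio, whatever its running time. The hard valuations are weighted matroid rank functions. These are gross substitutes~\cite{PL}, a class for which social welfare can be maximized \emph{exactly} with polynomial communication~\cite{NS}.

\subsubsection{Proportionality and envy-freeness}

Even when a fully proportional allocation is promised to exist, polynomial communication cannot find an $N^{-o(1)}$-Prop allocation. The same holds for envy-freeness (Corollary~\ref{cor:fair}).

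\subsubsection{The tradeoff for arborescence instances}

In an arborescence instance, every player but one has an item of her own. She can be compensated for its loss only with many small items. The additive version is the max-min degree arborescence problem~\cite{BCG}, which is regarded as capturing much of the difficulty of Santa Claus~\cite{BR,Bam}.

Our hard instances have this form. For all such instances we give a protocol with communication $N^{O(\sqrt{\log(1/\eps)/\eps})}$ (Theorem~\ref{thm:upper}). So on this class the correct exponent is $\widetilde\Theta(1/\sqrt\eps)$, rather than the $1/\eps$ of the known algorithms. The protocol is not computationally efficient. For general instances we do not close the gap between the exponents $1/\sqrt\eps$ and $1/\eps$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{c|c|c}
 & necessary & sufficient\\ \hline
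max-min value & $N^{\Omega(1/\sqrt\eps)}$ (Thm.~\ref{thm:lower}) & $N^{O(1/\eps)}$ \cite{BMR}\\
max-min value, arborescences & $N^{\Omega(1/\sqrt\eps)}$ (Thm.~\ref{thm:lower}) & $N^{\widetilde O(1/\sqrt\eps)}$ (Thm.~\ref{thm:upper})\\
proportionality & $N^{\Omega(1/\sqrt\eps)}$ (Cor.~\ref{cor:fair}) & $N^{O(1/\eps)}$ \cite{BMR}\\
envy-freeness & $N^{\Omega(1/\sqrt\eps)}$ (Cor.~\ref{cor:fair}) & not addressed
\end{tabular}
\caption{Communication for a factor $N^\eps$ with submodular valuations.}\label{tbl}
\end{table}

\subsection{Ideas behind our proofs}

In an arborescence instance, one player takes items from others, who must take items from others in turn. An allocation is therefore a tree.

\subsubsection{Passing information through competition}

For the lower bound, each of $h$ levels of the tree chooses one of $N^{\Omega(1)}$ permutations. The private valuations at the leaves decide which $h$-tuples of permutations are acceptable. This hides a \textsc{Disjointness} instance of size $N^{\Omega(h)}$. The obstacle is that a leaf cannot be told the tuple, since there are far more tuples than players.

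We pass the tuple to the leaves through their competition for items. Choosing $\pi$ displaces the players named $(v,z)$ for which the vector $z$ is $v$ permuted by $\pi$. All permutations draw on the same small pool of names. A player $(v,z)$ can ask for an item named by some coordinates of $v$ and some coordinates of $z$. If the two sets of coordinates complement each other under $\pi$, then all displaced players ask for different items. If they are far from doing so, the players crowd onto very few items. The items that remain usable thus reveal $\pi$.

An $\alpha$-approximate solution may discard all but a $1/\alpha$ fraction of the branches at each level, which relieves the crowding by a factor $\alpha^{\Theta(h)}$. Each level needs that much branching to compensate. So $N=\alpha^{\Theta(h^2)}$, which explains the square root.

The same slack blurs what the leaves learn about the tuple. To keep the valuations submodular, we impose the checks of an expander code. These force the relevant tuples into well-separated clusters.

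\subsubsection{Forgetting ancestors}

The known algorithms grow a random tree and condition each choice on all $O(1/\eps)$ ancestors. Each ancestor costs a factor $N$. We identify two entropy conditions under which a stretch of ancestors can be forgotten safely. Forgetting whenever one of them holds leaves only $\widetilde O(1/\sqrt\eps)$ ancestors in memory.

\subsection{Related work}

The closest works are \cite{PR,CCK,BMR}, discussed above. For XOS valuations, nearly linear lower bounds are known for value queries~\cite{BBKS}, but they do not extend to communication: demand queries give an $O(\sqrt n)$-approximation even for subadditive valuations~\cite{CFHLZ}. Dobzinski and Vondr\'ak~\cite{DV} proved constant-factor communication lower bounds for submodular welfare. Recent low-communication protocols for additive valuations~\cite{Fei,LLTZ} concern relaxed fairness notions that can always be met.

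Bamas~\cite{Bam}, building on Li and Laekhanukit~\cite{LL}, constructed integrality gaps for additive arborescences from heavily overlapping subtrees. Those results limit particular linear programs, whereas ours limits every protocol. Bamas and Rohwedder~\cite{BR} showed that subsampling removes congestion between distant branches, an idea on which our protocol builds.

We borrow several other tools. The private valuations are the matroids of Balcan and Harvey~\cite{BH}. Reductions from multiparty \textsc{Disjointness} to allocation problems go back to Nisan~\cite{Nis}. Our competition gadget was suggested by conditional disclosure of secrets~\cite{GIKM}. Expander codes are due to Sipser and Spielman~\cite{SS}, and the clustering of their near-codewords is used, for example, in~\cite{ABN}. The protocol uses the halving method from learning theory~\cite{Lit} and a standard uniformization argument (compare~\cite{ANSTV}).

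Section~\ref{sec:model} gives the model, and Section~\ref{sec:upper} gives the protocol. Sections~\ref{sec:approach} and~\ref{sec:lower} prove the main theorem and can be read independently of Section~\ref{sec:upper}. Section~\ref{sec:fair} treats proportionality and envy-freeness.

\section{Model}\label{sec:model}

\subsection{Fair division}

Write $[k]=\{1,\dots,k\}$. Logarithms are to base $2$. There are $n$ players and a set $M$ of $m$ items, and $N=n+m$. Each valuation $v_i:2^M\to\mathbb R_{\ge0}$ is monotone with $v_i(\emptyset)=0$. It is also \emph{submodular}:
\[
v_i(S)+v_i(T)\ge v_i(S\cup T)+v_i(S\cap T).
\]
An \emph{allocation} is a partition $(A_1,\dots,A_n)$ of $M$. Its \emph{value} is $\min_i v_i(A_i)$, and $\OPT$ is the largest value of an allocation. By monotonicity, leftover items may be handed out arbitrarily.

The problem $\gap$ is to distinguish $\OPT\ge1$ from $\OPT<N^{-\eps}$. Throughout, $\eps$ is fixed and $N$ grows. Terms $o(\cdot)$ may depend on $\eps$.

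\begin{definition}
An \emph{$\eps$-arborescence instance} is given by a public directed graph without loops. Each vertex is a \emph{player} or a \emph{sink}, and sinks have no outgoing arcs. One player, the \emph{root}, has no incoming arcs. Every vertex except the root is also an item. Player $u$ has the valuation
\[
v_u(S)=\mathbf 1[u\in S]+f_u(S\cap\Out(u)),
\]
where $\Out(u)$ is her set of out-neighbors. The private function $f_u$ is monotone and submodular, with $f_u(\emptyset)=0$ and $f_u(\{v\})\le N^{-\eps}$ for all $v$. We call $u$ the player's \emph{own item}.
\end{definition}

\subsection{Communication complexity}

Players write on a common blackboard and have public randomness and unlimited computing power. A protocol may err with probability $1/3$. Its cost is the worst-case number of bits written. Lower bounds in this model also apply to private channels.

An $N^\eps$-approximation protocol solves $\gap$ with $n$ extra bits, in which the players report whether they received at least $N^{-\eps}$. As in~\cite{PR}, a single value takes polynomially many bits. The following theorem therefore gives a protocol of cost $N^{O(1/\eps)}$.

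\begin{theorem}[\cite{BMR}]\label{thm:bmr}
For every fixed $\eps>0$, an allocation of value at least $N^{-\eps}\,\OPT$ can be found for submodular valuations by a randomized algorithm with value queries in time $N^{O(1/\eps)}$.
\end{theorem}

\section{An upper bound for arborescence instances}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Fix $\eps\in(0,1/2]$. Protocol~\ref{pro} has cost $N^{O(\sqrt{\log(1/\eps)/\eps})}$. On every $\eps$-arborescence instance with $\OPT\ge1$, it finds an allocation of value at least $N^{-\eps}$ with probability $1-o(1)$.
\end{theorem}

The players maintain a public list of trees that might be solutions, and try to assemble an allocation from random pieces of them. Either this works, or some player can rule out a noticeable fraction of the list.

\subsection{Candidates}

A \emph{profile} is a sequence $(K_1,\dots,K_D)$ of powers of two, each at least $N^{3\eps/4}$, whose product is at most $N$. Thus $D\le2/\eps$, and the number of profiles is some $\Lambda_0=N^{o(1)}$. Let $\Lambda=2\Lambda_0(1+\ln N)$. A set $A\subseteq\Out(u)$ is \emph{good} for $u$ if
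\[
f_u(S)\ge \frac{|S|}{\Lambda|A|}\qquad\text{for all }S\subseteq A.
\]
A subtree of the graph \emph{has} this profile if each vertex of depth $\ell-1$ has $K_\ell$ children and the vertices of depth $D$ are sinks. It is a \emph{candidate} if it starts at the root. It is \emph{valid} if every set of children is good for its parent.

\begin{lemma}\label{lem:valid}
If $\OPT\ge1$, then some profile has a valid candidate.
\end{lemma}

\begin{proof}
Fix an allocation of value at least $1$. Starting at the root, let the children of a player be the out-neighbors she holds. Each item has one holder, so this gives a tree. No player $u$ in it holds her own item, so $f_u$ is at least $1$ on her children.

We show from the leaves up that every vertex $u$ of this tree starts a valid subtree with some profile. A sink has the empty profile. For a player, group the children by profile. By subadditivity, some group has value at least $1/\Lambda_0$.

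Add the members of this group one at a time, and let $a_v$ be the marginal value of $v$. The $a_v$ sum to at least $1/\Lambda_0$. By submodularity, $f_u(S)\ge\sum_{v\in S}a_v$ for every subset $S$ of the group. For some $j$, the $j$th largest $a_v$ is at least $1/(j\Lambda_0(1+\ln N))$.

Let $K$ be the largest power of two not exceeding $j$. The $K$ members with the largest $a_v$ form a good set. Since $a_v\le N^{-\eps}$, we have $K\ge N^\eps/\Lambda\ge N^{3\eps/4}$. The resulting subtree has at most $N$ leaves, so it has a profile.
\end{proof}

Fix a profile, and define
\[
\lambda=\Big\lfloor\frac\eps2\log N\Big\rfloor,\qquad K'_\ell=\frac{K_\ell}{2^\lambda}\ge N^{\eps/4},\qquad \kappa(b,\ell)=\sum_{j=b+1}^{\ell}\log K'_j .
\]
For a player $u$ at depth $\ell-1$ and sets $S,I\subseteq\Out(u)$, let
\[
g(S)=\min_{T\subseteq S}\big(\Lambda K_\ell f_u(T)+|S\setminus T|\big),\qquad
B(I)=\{v\in \Out(u): g(I\cup\{v\})-g(I)<\tfrac12\}.
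\]
The function $g$ is the convolution of a monotone submodular function with cardinality, so it is monotone and submodular~\cite{Lov}. It satisfies $g(S)\le|S|$ and $g(S)\le\Lambda K_\ell f_u(S)$. On subsets of a good set of size $K_\ell$ it equals $|S|$.

\begin{lemma}\label{lem:object}
If $|I|<K'_\ell$, then a good set $A$ of size $K_\ell$ has fewer than $2K'_\ell$ elements in $B(I)$.
\end{lemma}

\begin{proof}
By submodularity, $|A\cap B(I)|=g(A\cap B(I))\le g(I)+|A\cap B(I)|/2$. Also $g(I)<K'_\ell$.
\end{proof}

\subsection{A walk with short memory}

Let $\mathcal S$ be a nonempty set of candidates with the fixed profile. Choose a uniform member of $\mathcal S$ and then a uniform leaf. Let $\mu$ be the distribution of the path $(u_0,\dots,u_D)$ to that leaf. For $Z\subseteq\{0,\dots,D\}$, write $u_Z=(u_j)_{j\in Z}$, and write $\mu(u_Z)$ for the marginal. Let $H$ denote Shannon entropy.

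\begin{lemma}\label{lem:uniform}
There is a nonzero restriction $\nu$ of $\mu$ to a set of paths with the following properties. Let $U$ be drawn from $\nu$, normalized. For every $Z$ and every path $u$ in the support of $\nu$:
\begin{enumerate}
\item[(a)] $\mu(u_Z)\ge N^{-|Z|-o(1)}$ and $\nu(u_Z)\ge N^{-o(1)}\mu(u_Z)$.
\item[(b)] $\Pr[U_Z=u_Z]=2^{-H(U_Z)}N^{\pm o(1)}$.
\item[(c)] If $Z\subseteq\{0,\dots,b\}$ and $\ell>b$, then $H(U_\ell\mid U_Z)\ge\kappa(b,\ell)+\lambda(\ell-b)-o(\log N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discard the paths with $\mu(u_Z)<N^{-|Z|}2^{-D-3}$ for some $Z$. They have mass at most $1/4$. Classify the others by the vector $(\lfloor\log\mu(u_Z)\rfloor)_Z$. There are $C=N^{o(1)}$ classes. Let $\nu$ be the restriction to the heaviest class, which has mass at least $3/(4C)$.

While some $u_Z$ has $0<\nu(u_Z)<\mu(u_Z)/(2^{D+2}C)$, delete all paths that agree with it. Each pair $(Z,u_Z)$ is used at most once, so this deletes mass at most $1/(2C)$. Now (a) holds. For each $Z$, the nonzero values $\nu(u_Z)$ lie within a factor $N^{o(1)}$ of each other, which gives (b).

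Given the candidate and $u_0,\dots,u_b$, the vertex $u_\ell$ is uniform over $K_{b+1}\cdots K_\ell$ distinct vertices. By (a), every value of $U_\ell$ then has probability at most $N^{o(1)}/(K_{b+1}\cdots K_\ell)$ given $U_0,\dots,U_b$. This gives (c).
\end{proof}

We now define the set $Z_\tau$ of depths that are remembered at depth $\tau$. Let $Z_0=\{0\}$. A \emph{prefix} of $Z_{\tau-1}$ is a nonempty set consisting of its smallest elements. A prefix $P$ with largest element $c$ is \emph{admissible at $\tau$} if one of the following holds:
\begin{align}
H(U_\ell\mid U_P)-H(U_\tau\mid U_P)&\ge\kappa(\tau,\ell)&&\text{for all }\tau<\ell\le D,\tag{R1}\\
H(U_\ell\mid U_P,U_\tau)&\ge\kappa(c,\ell)&&\text{for all }\tau<\ell\le D.\tag{R2}
\end{align}
Let $Z_\tau=P\cup\{\tau\}$ for the shortest admissible prefix $P$. If there is none, let $Z_\tau=Z_{\tau-1}\cup\{\tau\}$. These sets behave like a stack: if $c\in Z_\tau$, then $Z_c$ is a prefix of each of $Z_c,\dots,Z_\tau$.

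The \emph{walk} starts at the root. Its \emph{state} at depth $j$ is $u_{Z_j}$, and it draws $u_{j+1}$ from the law of $U_{j+1}$ given $U_{Z_j}=u_{Z_j}$. Induction on $j$ gives the following \emph{consistency} property. If $b\in Z_j$, then given the state at depth $b$, the pair $(u_{Z_j},u_{j+1})$ has the law of $(U_{Z_j},U_{j+1})$ given $U_{Z_b}=u_{Z_b}$.

The next two lemmas show that the walk remembers little and still spreads out.

\begin{lemma}\label{lem:short}
Every $Z_r$ has size $O(\sqrt{\log(1/\eps)/\eps})$.
\end{lemma}

\begin{proof}
Write $Z_r=\{c_0<\dots<c_s=r\}$ and $P_j=\{c_0,\dots,c_j\}$. We may assume $s\ge4$. Since $c_{j+1}$ is still remembered,
\begin{equation}\label{eq:notadm}
P_j\text{ is not admissible at any }\tau\text{ with }c_{j+1}<\tau\le r.
\end{equation}
Fix $j$ with $2\le j\le s-2$, and let $n_j=c_{j+1}-c_j$. For $\ell\ge c_j$, define
\[
G(\ell)=H(U_\ell\mid U_{P_j})-\kappa(c_j,\ell),\qquad \phi(\tau)=\min_{\ell\ge\tau}G(\ell).
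\]
Let $E$ minimize $G$ over $\ell>c_{j+1}$. Then $P_j$ satisfies (R1) at $E$, so $E>r$ by \eqref{eq:notadm}. Lemma~\ref{lem:uniform}(c) gives
\[
\phi(c_{j+1}+1)=G(E)\ge\lambda(r-c_j).
\]
On the other hand, $\phi(c_j)\le G(c_j)=0$. Hence some $\tau\in[c_j,c_{j+1}]$ has
\[
\phi(\tau+1)-\phi(\tau)\ge J_j:=\frac{\lambda(r-c_j)}{2n_j}>0.
\]
This forces $\phi(\tau)=G(\tau)$, so $G(\ell)-G(\tau)\ge J_j$ for all $\ell>\tau$. For all such $\ell$,
\[
H(U_\ell\mid U_{P_{j-2}},U_\tau)\ge H(U_\ell\mid U_{P_j},U_\tau)\ge H(U_\ell\mid U_{P_j})-H(U_\tau\mid U_{P_j})\ge\kappa(\tau,\ell)+J_j .
\]
By \eqref{eq:notadm}, $P_{j-2}$ fails (R2) at $\tau$. Therefore $J_j<\kappa(c_{j-2},\tau)\le\kappa(c_{j-2},c_{j+1})$.

Summing over $j$ gives $\sum_jJ_j\le3\kappa(0,D)\le3\log N$, so $\sum_j(r-c_j)/n_j=O(1/\eps)$. Also $\sum_jn_j/(r-c_j)\le\sum_{i=1}^r1/i=O(\log(1/\eps))$. By Cauchy--Schwarz, $(s-3)^2$ is at most the product of these two sums.
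\end{proof}

\begin{lemma}\label{lem:spread}
For all $b<\ell$, every state at depth $b$ and every vertex $v$,
\[
\Pr[u_\ell=v\mid u_{Z_b}]\le N^{o(1)}2^{-\kappa(b,\ell)}.
\]
\end{lemma}

\begin{proof}
We use induction on $\ell-b$. Since $D\le2/\eps$, the factors $N^{o(1)}$ are multiplied only a bounded number of times. If $b\in Z_{\ell-1}$, the claim follows from consistency and Lemma~\ref{lem:uniform}(b,c).

Otherwise, let $c<b<\tau$, where $c$ and $\tau$ are consecutive elements of $Z_{\ell-1}$. Then $P=Z_c$ was admissible at $\tau$, we have $Z_\tau=P\cup\{\tau\}$, and $P\subseteq Z_b$. By consistency,
\[
\Pr[u_\ell=v\mid u_{Z_b}]=\sum_w\Pr[u_\tau=w\mid u_{Z_b}]\cdot\Pr[U_\ell=v\mid U_P=u_P,\,U_\tau=w].
\]
If (R2) holds, then by Lemma~\ref{lem:uniform}(b) each second factor is at most $N^{o(1)}2^{-\kappa(c,\ell)}$. This suffices because $c<b$.

If (R1) holds, then by induction and Lemma~\ref{lem:uniform}(b) each first factor is at most
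\[
N^{o(1)}\,2^{-\kappa(b,\tau)+H(U_\tau\mid U_P)}\,\Pr[U_\tau=w\mid U_P=u_P].
\]
Summing over $w$ gives at most $N^{o(1)}2^{-\kappa(b,\tau)+H(U_\tau\mid U_P)-H(U_\ell\mid U_P)}$. By (R1), this is at most $N^{o(1)}2^{-\kappa(b,\ell)}$.
\end{proof}

\subsection{The protocol}

\begin{protocol}\label{pro}
For each nonempty profile in turn, let $\mathcal S$ be the set of all its candidates, and proceed as follows.
\begin{enumerate}
\item If $\mathcal S$ is empty, move to the next profile. Otherwise everyone computes the walk for $\mathcal S$, breaking ties by a fixed rule.
\item Player $u$ \emph{objects} if there are a depth $\ell$, a state at depth $\ell-1$ that ends in $u$, and a set $I$ with $|I|<K'_\ell$, such that the walk steps from that state into $B(I)$ with probability more than $1/2$. Each player announces whether she objects.
\item If anyone objects, the first such player $u$ announces $\ell$ and $B(I)$. Delete from $\mathcal S$ each candidate in which $u$ has depth $\ell-1$ and has at least $2K'_\ell$ children in $B(I)$. Return to step 1.
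\item If no one objects, grow a random tree with public coins. Each node of depth $\ell-1$ receives $K'_\ell$ ordered children, drawn as independent steps of the walk from its state. A vertex may occur at several nodes. A child is \emph{useful} if it is not in $B(I)$, where $I$ is the set of its earlier siblings. The players announce their useful children, form the allocation described below, and stop.
\end{enumerate}
If all profiles are exhausted, declare that $\OPT<1$.
\end{protocol}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Lemma~\ref{lem:object}, a valid candidate is never deleted. So if $\OPT\ge1$, Lemma~\ref{lem:valid} shows that the profiles are not exhausted.

\emph{Communication cost.} Let $R$ be the bound from Lemma~\ref{lem:short}. Consider an objection at the state $u_Z$. By Lemma~\ref{lem:uniform}(a),
\[
\mu(u_Z\text{ and }u_\ell\in B(I))\ge\nu(u_Z)/2\ge N^{-o(1)}\mu(u_Z).
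\]
The candidates that are not deleted contribute at most $(2K'_\ell/K_\ell)\mu(u_Z)=2^{1-\lambda}\mu(u_Z)$ to the left side. Hence the deleted fraction of $\mathcal S$ is at least $N^{-o(1)}\mu(u_Z)\ge N^{-R-1}$.

A candidate is determined by its parent function, so there are at most $(N+1)^N$ candidates. There are therefore $N^{R+O(1)}$ objections over all profiles. Each costs $O(N)$ bits, and step 4 costs $O(DN)$ bits.

\emph{Correctness of step 4.} Since no one objects, each child is useful with probability at least $1/2$, whatever its earlier siblings are. With probability $1-o(1)$, every node of depth $\ell-1$ thus has at least $K'_\ell/4$ useful children, for all $\ell$. The useful children of a node are distinct vertices. By submodularity, every subset $S$ of them has $g(S)\ge|S|/2$.

Next fix a vertex $v$ and a depth $\ell$. Let $Y_b$ be the expected number of occurrences of $v$ at depth $\ell$, given the tree down to depth $b$. By Lemma~\ref{lem:spread}, each node contributes at most $N^{o(1)}$ to this expectation, and in particular $Y_0\le N^{o(1)}$. Given the tree down to depth $b$, the variable $Y_{b+1}$ has mean $Y_b$ and is a sum of independent terms in $[0,N^{o(1)}]$. By the Chernoff bound, $Y_{b+1}\le2Y_b+N^{o(1)}$ except with probability $N^{-2}$. So with probability $1-o(1)$, every vertex occurs at most $\Gamma=N^{o(1)}$ times in the tree.

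For each player $u$ in the tree, fix one occurrence and let $F_u$ be its set of useful children. Each item lies in at most $\Gamma$ of these sets. By Hall's theorem, there are disjoint subsets $F'_u\subseteq F_u$ with $|F'_u|=\lfloor|F_u|/\Gamma\rfloor$. Give $F'_u$ to $u$, and let each player outside the tree keep her own item. If the chosen occurrence of $u$ has depth $\ell-1$, then
\[
f_u(F'_u)\ge\frac{|F'_u|}{2\Lambda K_\ell}\ge N^{-o(1)}2^{-\lambda}\ge N^{-\eps}.\qedhere
\]
\end{proof}

\section{Lower bound approach}\label{sec:approach}

In $t$-party \textsc{Disjointness}, party $i$ holds a subset $\mathcal A_i$ of a universe $Y$. It is promised that either the sets are pairwise disjoint, or they have one element in common and are otherwise disjoint.

\begin{lemma}[\cite{BJKS}]\label{lem:disj}
Every randomized blackboard protocol that distinguishes the two cases has cost $\Omega(|Y|/t^2)$.
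\end{lemma}

Party $i$ will encode $\mathcal A_i$ in a matroid. The next lemma is a special case of the construction of Balcan and Harvey~\cite{BH}. We include a short proof.

\begin{lemma}\label{lem:matroid}
Let $\alpha$ and $t$ be positive integers such that $2\alpha$ divides $t$. Let $\mathcal U$ be an indexed family of subsets of a finite set $X$, any two of which share at most $t/(16\alpha^2)$ elements. For every subfamily $\mathcal B\subseteq\mathcal U$ there is a matroid rank function $g$ on $X$ such that:
\begin{enumerate}
\item[(a)] $g(U)\le t/(2\alpha)$ for all $U\in\mathcal B$.
\item[(b)] $g(T)=t$ whenever $|T|=t$ and $T$ is contained in a member of $\mathcal U\setminus\mathcal B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\subseteq X$ and $J\subseteq\mathcal B$, let $U(J)$ be the union of the members of $J$, and define
\[
\varphi(S,J)=|S\cup U(J)|-\sum_{U\in J}\Big(|U|-\frac t{2\alpha}\Big),\qquad
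g(S)=\min\Big(t,\ \min_{|J|\le4\alpha}\varphi(S,J)\Big).
\]
The function $\varphi$ is a coverage function minus an additive function, so it is submodular in the pair $(S,J)$. If $|J|\le8\alpha$, the pairwise intersections within $J$ have total size at most $|J|t/(4\alpha)$. Hence
\begin{equation}\label{eq:phi}
\varphi(S,J)\ge|S\setminus U(J)|+\frac{|J|\,t}{4\alpha}.
\end{equation}
So $g$ is nonnegative, and $g(S)\le\varphi(S,J)$ holds for all $|J|\le8\alpha$. It is also monotone and integer-valued, and $g(S)\le\varphi(S,\emptyset)=|S|$.

To check submodularity, take sets $S$ and $S'$. If either has value $t$, the inequality follows from monotonicity. Otherwise let $J$ and $J'$ attain their minima. Then
\[
g(S)+g(S')\ge\varphi(S\cup S',J\cup J')+\varphi(S\cap S',J\cap J')\ge g(S\cup S')+g(S\cap S').
\]
Thus $g$ is a matroid rank function. For (a), take $J=\{U\}$. For (b), use $|T\setminus U(J)|\ge t-|J|t/(16\alpha^2)$ in \eqref{eq:phi}.
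\end{proof}

Two tasks remain. We need a family $\mathcal U$ that is much larger than the instance. We also need a public instance in which every approximately fair allocation confines two claimants, belonging to different parties, to the same member of $\mathcal U$.

\section{Subpolynomial approximation is hard for submodular valuations}\label{sec:lower}

\begin{theorem}\label{thm:lower}
There is a constant $c_0>0$ with the following property. For every sufficiently small $\eps>0$ and infinitely many $N$, every randomized protocol for $\gap$ has cost at least $N^{c_0/\sqrt\eps}$. This holds even for $\eps$-arborescence instances in which all valuations are weighted matroid rank functions.

In particular, no protocol with polynomial communication approximates $\OPT$ within a factor $N^{o(1)}$.
\end{theorem}

We first fix absolute constants. Let $\psi(\theta)=5H_2(\theta/5)$, where $H_2$ is the binary entropy function, so that $\psi(\theta)\to0$ as $\theta\to0$. Let $\gamma=10^{-7}$, and choose $0<\delta<\beta<\gamma/4$ such that
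\[
2\psi(11\beta)\le\gamma/8\qquad\text{and}\qquad\psi(\delta)\le\beta/16 .
\]
Let $h\ge1/\gamma$ be a multiple of $8$. Let $L=2^{h^3}$, and let $d$ be a large multiple of $L$. Set
\[
t=2^{dh/8},\qquad\alpha=2^{\lfloor\beta dh/32\rfloor-2},\qquad q=2^{\lceil2h^2/\delta\rceil},\qquad K=q^{5d}.
\]
These four numbers are powers of two. They satisfy $2\alpha\le t\le K$ and $16\alpha^2\le2^{\beta dh/16}$.

\subsection{Labels and checks}

We call the elements of $[h]$ \emph{levels}.

\begin{lemma}\label{lem:expander}
Each level can be placed in exactly five of $h/8$ \emph{checks} so that the following holds for every set $I$ of levels. If $|I|\le\gamma h$, at least $|I|$ checks contain exactly one level of $I$. If $|I|>\gamma h$, at least $\gamma h$ checks meet $I$.
\end{lemma}

\begin{proof}
Let each level pick five distinct checks at random. Fix $I$ of size $i\le\gamma h$, and reveal its $5i$ picks in order. Each pick repeats an earlier one with probability at most $80i/h$. If $I$ meets fewer than $3i$ checks, then at least $2i$ picks are repeats. The probability that this happens for some $I$ is at most
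\[
\sum_{1\le i\le\gamma h}(eh/i)^i\,2^{5i}\,(80i/h)^{2i}\le\sum_{i\ge1}10^{-i}<1.
\]
So we may assume that every such $I$ meets at least $3i$ checks. At least $2\cdot3i-5i=i$ of them meet $I$ exactly once. A larger set meets at least $3\lfloor\gamma h\rfloor\ge\gamma h$ checks.
\end{proof}

Split $[d]$ into blocks of size $L$, and let $G$ be the group of permutations that preserve every block. Then $|G|\le L^d$. The \emph{distance} between two permutations is the number of points where they differ. It is unchanged if both are composed with a third permutation, on either side.

Let $\Sigma\subseteq G$ be a maximal set with pairwise distances at least $d/2$. We call its elements \emph{labels}. Since $(L-j)!/L!\le(e/L)^j$, a random element of $G$ agrees with a given one on at least $d/2$ points with probability at most $2^d(e/L)^{d/2}$. By maximality,
\[
|\Sigma|\ge(L/4e)^{d/2}\ge L^{d/4}.
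\]

For a tuple $y\in\Sigma^h$ and a check $C$ with levels $\ell_1<\dots<\ell_s$, let $y_C=y_{\ell_s}\circ\dots\circ y_{\ell_1}$. By the pigeonhole principle, there are \emph{targets} $\rho_C\in G$ for which the set
\[
Y=\{y\in\Sigma^h: y_C=\rho_C\text{ for every check }C\}
\]
has size
\begin{equation}\label{eq:Y}
|Y|\ge L^{dh/4}/L^{dh/8}=2^{dh^4/8}.
\end{equation}
This set is the universe of the \textsc{Disjointness} instance.

A tuple $y$ \emph{violates} $C$ if $y_C$ is at distance at least $d/4$ from $\rho_C$. It is \emph{viable} if it violates at most $\beta h$ checks.

\begin{lemma}\label{lem:cluster}
The viable tuples can be partitioned into \emph{clusters} such that two tuples in one cluster differ on at most $2\beta h$ levels, and two tuples in different clusters differ on more than $\gamma h$ levels. Distinct elements of $Y$ lie in distinct clusters.
\end{lemma}

\begin{proof}
Suppose that $y$ and $y'$ differ exactly on a set $I$ with $|I|\le\gamma h$. If $C$ contains exactly one level of $I$, then $y_C$ and $y'_C$ are at distance at least $d/2$, so one of the two tuples violates $C$. By Lemma~\ref{lem:expander}, the two tuples together violate at least $|I|$ checks.

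Hence $|I|\le2\beta h$ if both are viable, and $I=\emptyset$ if both lie in $Y$. Since $4\beta<\gamma$, differing on at most $2\beta h$ levels is an equivalence relation on the viable tuples. Its classes are the clusters.
\end{proof}

\subsection{Types}

A \emph{type} $x$ specifies, for each check $C$ with levels $\ell_1<\dots<\ell_s$, subsets $A_0,\dots,A_s$ of $[d]$ of equal size with $A_s=\rho_C(A_0)$. The pair $(A_{i-1},A_i)$ is a \emph{probe} at level $\ell_i$. Thus a type has five probes at every level. The set $X$ of all types has size at most $2^{6dh}$.

The \emph{error} of a probe $(A,A')$ against a label $\pi$ is the set $\pi(A)\sd A'$. Let $e_\ell(x,\pi)$ be the total size of the errors of the five probes of $x$ at level $\ell$. For a tuple $y$, let $e(x,y)=\sum_\ell e_\ell(x,y_\ell)$, and define
\[
T(y)=\{x:e(x,y)=0\},\qquad\Near(y)=\{x:e_\ell(x,y_\ell)\le\delta d\text{ for all }\ell\}.
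\]
If $y\in Y$, then $|T(y)|=t$, because each of the $h/8$ sets $A_0$ can be chosen freely and determines the rest.

\begin{lemma}\label{lem:pack}
Each cluster $\mathcal C$ can be given a set $U_{\mathcal C}\subseteq X$ such that:
\begin{enumerate}
\item[(a)] $\Near(y)\subseteq U_{\mathcal C}$ for all $y\in\mathcal C$.
\item[(b)] $|U_{\mathcal C}\cap U_{\mathcal C'}|\le t/(16\alpha^2)$ for distinct clusters $\mathcal C$ and $\mathcal C'$.
\end{enumerate}
Moreover, $|\Near(y)|\le t/(16\alpha^2)$ for every tuple $y$ that is not viable.
\end{lemma}

\begin{proof}
We begin with two counting facts.

First, let $\sigma$ and $\sigma'$ be permutations at distance at least $\Delta$. For every set $F$,
\begin{equation}\label{eq:linear}
\sigma(A)\sd\sigma'(A)=F\quad\text{has at most }2^{d-\Delta/2}\text{ solutions }A.
\end{equation}
Indeed, the left side is linear in $A$ over $\mathbb F_2$. Its kernel consists of the unions of cycles of $\sigma^{-1}\sigma'$, and there are at most $d-\Delta/2$ cycles.

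Second, call the list of all $5h$ errors of $x$ against $y$ its \emph{pattern}. For $\theta\le1$, there are at most $2^{\psi(\theta)dh}$ patterns of total size at most $\theta dh$. Once $y$ and the pattern are fixed, any one of the sets $A_i$ of a check determines the others. So each check allows at most $2^d$ choices, and at most $t$ types have that pattern.

Suppose that $y$ is not viable, and fix a pattern. For each check $C$ we have $A_s=y_C(A_0)\sd F$, where $F$ depends only on $y$ and the pattern. Hence $y_C(A_0)\sd\rho_C(A_0)=F$. If $C$ is violated, \eqref{eq:linear} leaves at most $2^{d-d/8}$ choices. Summing over patterns,
\[
|\Near(y)|\le2^{\psi(\delta)dh}\cdot t\,2^{-\beta dh/8}\le t\,2^{-\beta dh/16}\le t/(16\alpha^2).
\]

Now choose a representative $y$ of each cluster $\mathcal C$, and let
\[
U_{\mathcal C}=\{x:e(x,y)\le11\beta dh\}.
\]
Changing one level of a tuple changes $e$ by at most $5d$. So (a) follows from Lemma~\ref{lem:cluster} and $\delta<\beta$.

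For (b), let $y$ and $y'$ be the two representatives, and fix the patterns against both. By Lemmas~\ref{lem:expander} and~\ref{lem:cluster}, at least $\gamma h$ checks contain a level $\ell$ with $y_\ell\ne y'_\ell$. For the probe $(A,A')$ of such a check at level $\ell$, the two patterns determine $y_\ell(A)\sd y'_\ell(A)$. By \eqref{eq:linear}, the check allows at most $2^{d-d/4}$ choices. Therefore
\[
|U_{\mathcal C}\cap U_{\mathcal C'}|\le2^{2\psi(11\beta)dh}\cdot t\,2^{-\gamma dh/4}\le t\,2^{-\gamma dh/8}\le t/(16\alpha^2).\qedhere
\]
\end{proof}

Given $\mathcal A_i\subseteq Y$, party $i$ applies Lemma~\ref{lem:matroid} to the family $(U_{\mathcal C})$. She takes $\mathcal B$ to consist of the sets of the clusters that contain no element of $\mathcal A_i$. Let $g_i$ be the resulting rank function. Since $T(y)\subseteq\Near(y)$,
\begin{equation}\label{eq:high}
g_i(T(y))=t\qquad\text{for all }y\in\mathcal A_i .
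\end{equation}
Conversely, for every $y\in\Sigma^h$,
\begin{equation}\label{eq:low}
g_i(\Near(y))\ge t/\alpha\quad\Longrightarrow\quad y\text{ is viable and its cluster contains an element of }\mathcal A_i .
\end{equation}
Here viability follows from $g_i(S)\le|S|$ and Lemma~\ref{lem:pack}. The rest follows from Lemmas~\ref{lem:pack}(a) and~\ref{lem:matroid}(a).

\subsection{The instance}

Let $W$ be the set of lists of five pairs $(v,z)\in[q]^d\times[q]^d$. For a label $\pi$, let $W_\pi\subseteq W$ consist of the lists in which every pair satisfies $z_{\pi(k)}=v_k$ for all $k\in[d]$. Then $|W_\pi|=K$.

A probe $(A,A')$ \emph{reads} from a pair $(v,z)$ the entries $v_k$ with $k\in A$, followed by the entries $z_k$ with $k\notin A'$. These are exactly $d$ symbols. Let the five probes of $x$ at level $\ell$ read the five pairs of $w\in W$, in a fixed order. This defines a map $c_{\ell,x}:W\to[q]^{5d}$, whose codomain has size $K$.

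\begin{lemma}\label{lem:gadget}
We have $|c_{\ell,x}(W_\pi)|=K\,q^{-e_\ell(x,\pi)/2}$. In particular, $c_{\ell,x}$ is injective on $W_\pi$ when $e_\ell(x,\pi)=0$.
\end{lemma}

\begin{proof}
On $W_\pi$, the probe $(A,A')$ reads every $v_k$ except those with $k\notin A$ and $\pi(k)\in A'$. There are $|A'\setminus\pi(A)|$ exceptions. Since $|A|=|A'|$, this is half the size of the error. The five pairs vary independently.
\end{proof}

Let $\Omega=[t]\times W$. The graph has the following vertices.
\begin{itemize}
\item A \emph{junction} $p$ for each $p\in\Omega^\ell$ and $0\le\ell\le h$. The empty sequence is the root. A junction in $\Omega^h$ is \emph{final}.
\item A \emph{carrier} $(p,j,\pi)$ of level $\ell$, for each $\ell\in[h]$, $p\in\Omega^{\ell-1}$, $j\in[t]$ and $\pi\in\Sigma$.
\item A \emph{claimant} $(p,i)$ for each $p\in\Omega^h$ and $i\in[t]$.
\item A sink $(i,x,(j_1,a_1),\dots,(j_h,a_h))$ for each $i\in[t]$, $x\in X$, $j_\ell\in[t]$ and $a_\ell\in[q]^{5d}$.
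\end{itemize}
All vertices other than sinks are players. Their arcs and functions $f_u$ are as follows.
\begin{itemize}
\item A non-final junction $p$ points to all carriers $(p,j,\pi)$. She values them additively at $1/t$ each.
\item A carrier $(p,j,\pi)$ points to the $K$ junctions obtained by appending $(j,w)$ to $p$, for $w\in W_\pi$. She values them additively at $1/K$ each.
\item A final junction $p$ points to the $t$ claimants $(p,i)$. She values them additively at $1/t$ each.
\item A claimant $(p,i)$, where $p=((j_1,w_1),\dots,(j_h,w_h))$, points to one sink of each type $x$, namely
\[
\big(i,\,x,\,(j_1,c_{1,x}(w_1)),\dots,(j_h,c_{h,x}(w_h))\big).
\]
Her value for the sinks with types in $S\subseteq X$ is $g_i(S)/t$.
\end{itemize}
The name of a junction does not record any label, which keeps the instance small. Only the claimants $(\cdot,i)$ depend on $\mathcal A_i$. Every valuation, including the term for the player's own item, is a weighted matroid rank function.

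\begin{lemma}\label{lem:complete}
If some $y\in Y$ lies in every $\mathcal A_i$, then $\OPT\ge1$.
\end{lemma}

\begin{proof}
Call a player \emph{active} if she is the root or her own item has been taken. An active junction $p\in\Omega^{\ell-1}$ with $\ell\le h$ takes the $t$ carriers $(p,j,y_\ell)$. Active carriers and active final junctions take all their out-neighbors. An active claimant takes her sinks with types in $T(y)$. Everyone else keeps her own item. By \eqref{eq:high}, every player has value at least $1$.

Distinct active junctions take disjoint sets, and so do distinct active carriers. An active claimant has $w_\ell\in W_{y_\ell}$ for all $\ell$. For $x\in T(y)$, each map $c_{\ell,x}$ is injective on $W_{y_\ell}$ by Lemma~\ref{lem:gadget}. So a sink that is taken determines its claimant, and no item is taken twice.
\end{proof}

\begin{lemma}\label{lem:sound}
If $\OPT\ge1/\alpha$, then two of the sets $\mathcal A_i$ intersect.
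\end{lemma}

\begin{proof}
Fix an allocation of value at least $1/\alpha$. A player without her own item holds out-neighbors worth at least $1/\alpha$. We can therefore select a tree, starting from the root:
\begin{itemize}
\item for each selected non-final junction, select exactly $t/\alpha$ carriers that she holds;
\item for each selected carrier, select exactly $K/\alpha$ junctions that she holds;
\item for each selected final junction, select two claimants that she holds, which is possible since $t/\alpha\ge2$.
\end{itemize}
No vertex is selected twice, because each item has one holder. So the tree has $(tK/\alpha^2)^h$ final junctions.

The carriers above a selected final junction $p$ define a tuple $y(p)\in\Sigma^h$. Different branches may have different tuples. Call a sink \emph{far} if it is an out-neighbor of a selected claimant $(p,i)$, she holds it, and its type is not in $\Near(y(p))$.

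We bound the number of far sinks. For each of them, some carrier above its holder has a level $\ell$ and a label $\pi$ with $e_\ell(x,\pi)>\delta d$, where $x$ is the sink's type. Fix a selected carrier of level $\ell$ with label $\pi$, and fix such a type $x$. Consider the sinks of type $x$ to which claimants below this carrier point.
\begin{itemize}
\item The index $i$ has at most $t$ values.
\item The first $\ell-1$ pairs and the index $j_\ell$ are fixed by the carrier.
\item The entry $a_\ell$ lies in $c_{\ell,x}(W_\pi)$. By Lemma~\ref{lem:gadget}, it has at most $Kq^{-\delta d/2}\le K2^{-dh^2}$ values.
\item The remaining pairs have at most $(tK)^{h-\ell}$ values.
\end{itemize}
There are at most $t(tK)^{\ell-1}$ selected carriers of level $\ell$. Summing over levels, carriers and types, the number of far sinks is at most
\[
h\,t\,|X|\,(tK)^h\,2^{-dh^2}<(tK/\alpha^2)^h .
\]
The inequality holds because $h\,t\,|X|\,\alpha^{2h}\le h\,2^{7dh+dh^2/4}<2^{dh^2}$.

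Hence some selected final junction $p$ has two selected claimants $(p,i)$ and $(p,i')$ that hold no far sink. Neither holds her own item. So $g_i$ and $g_{i'}$ are both at least $t/\alpha$ on $\Near(y(p))$. By \eqref{eq:low}, the cluster of $y(p)$ contains an element of $\mathcal A_i$ and an element of $\mathcal A_{i'}$. By Lemma~\ref{lem:cluster}, these are the same element.
\end{proof}

\subsection{Communication cost}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We have $\log|\Omega|=O(dh^2)$, $\log|\Sigma|\le dh^3$ and $\log|X|\le6dh$. So $N\le2^{Cdh^3}$ for an absolute constant $C$. The size $N$ does not depend on the sets $\mathcal A_i$, and it tends to infinity with $d$.

Given a small $\eps$, let $h$ be the largest multiple of $8$ with $\eps\le\beta/(64Ch^2)$. Then $h=\Theta(1/\sqrt\eps)$. For large $d$,
\[
\alpha\ge2^{\beta dh/64}\ge N^\eps .
\]
Every singleton value $f_u(\{v\})$ is at most $1/t\le N^{-\eps}$, so the instance is an $\eps$-arborescence instance.

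If the sets $\mathcal A_i$ have a common element, then $\OPT\ge1$ by Lemma~\ref{lem:complete}. If they are pairwise disjoint, then $\OPT<1/\alpha\le N^{-\eps}$ by Lemma~\ref{lem:sound}.

The $t$ parties can simulate any protocol for $\gap$. Party $i$ speaks for the claimants $(\cdot,i)$, and party $1$ also speaks for the junctions and carriers. By Lemma~\ref{lem:disj} and \eqref{eq:Y}, the cost is
\[
\Omega(|Y|/t^2)=\Omega\big(2^{dh^4/8-dh/4}\big),
\]
which is at least $N^{h/(9C)}$ for large $d$. This proves the first statement.

A protocol with ratio $N^{o(1)}$ and cost $N^k$ would solve $\gap$ at cost $N^k+n$, for every fixed $\eps$ and all large $N$. This is impossible once $c_0/\sqrt\eps>k+1$.
\end{proof}

\section{Proportionality and envy-freeness}\label{sec:fair}

We now return to the fairness notions of~\cite{PR}. As in their lower bounds for more than two players, we add a player who must receive a designated item.

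\begin{corollary}\label{cor:fair}
Let $P\in\{\mathrm{Prop},\mathrm{EF}\}$, and let $\eps>0$ be sufficiently small. For submodular valuations and infinitely many $N$, it takes $N^{\Omega(1/\sqrt\eps)}$ bits to distinguish instances with a $1$-$P$ allocation from instances with no $N^{-\eps}$-$P$ allocation.

For $P=\mathrm{Prop}$, a protocol of cost $N^{O(1/\eps)}$ finds an $N^{-\eps}$-$P$ allocation whenever a $1$-$P$ allocation exists.
\end{corollary}

\begin{proof}
For the upper bound, scale each valuation so that $v_i(M)=n$ and apply Theorem~\ref{thm:bmr}.

For the lower bounds, take an instance from Theorem~\ref{thm:lower} with parameter $2\eps$ and size $N_0$. Each item is worth at most $1$ to each player, so $v_i(M)\le N_0$.

\emph{Proportionality.} Add $m$ new players, each with a new item that is the only item she values. There are now $N_0$ players. Let $z$ be one of the new items, and give it the additive value $N_0-v_i(M)$ for each original player $i$. The proportional share of every original player is now $1$.

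For $c>0$, a $c$-Prop allocation must give each new item to its new player. So for $c\in(0,1]$, a $c$-Prop allocation exists if and only if $\OPT\ge c$.

\emph{Envy-freeness.} Add one item $z$ and one player who values only $z$. Replace each original valuation by the submodular function
\[
\min\big(1,\ v_i(S\cap M)+\mathbf 1[z\in S]\big).
\]
If $\OPT\ge1$, every player can receive her maximum possible value, so a $1$-EF allocation exists. In a $c$-EF allocation with $c>0$, the new player holds $z$. Every original player values that bundle at $1$, so $\OPT\ge c$.

In both cases the new size $N$ satisfies $N_0\le N\le3N_0\le N_0^2$. Hence $N^{-\eps}\ge N_0^{-2\eps}$, and the claim follows from Theorem~\ref{thm:lower}.
\end{proof}

\section{Conclusion}

For many players with submodular valuations, polynomial communication approximates the max-min value and the best proportionality ratio within $N^\eps$ for every fixed $\eps$, and within no subpolynomial factor. On arborescence instances, the cost of a factor $N^\eps$ is $N^{\widetilde\Theta(1/\sqrt\eps)}$.

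General instances also allow long chains in which players exchange single large items. Such chains offer no opportunity to subsample, and the proof of Lemma~\ref{lem:short} does not cover them. We do not know whether they raise the exponent from $1/\sqrt\eps$ toward $1/\eps$. It also remains open whether the savings of Protocol~\ref{pro} can be obtained in running time, and whether envy-freeness is strictly harder to approximate than proportionality.

\end{document}
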